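\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\wt}{wt}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
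\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ol}{\overline}
\newcommand{\sm}{\smallsetminus}

\title[Eisenstein classes without cusps]{Eisenstein classes without cusps, flat tori and torsion in the homology of norm one groups of division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be a division algebra of degree $n\ge 3$ over an imaginary quadratic field, ramified only above a prime $p$, where $p$ is odd or $8\nmid n$. The congruence subgroups of $\SL_1(D)$ are cocompact lattices in $\SL_n(\C)$, and up to the rank $n-1$ their complex cohomology consists of invariant forms. We show that the integral homology behaves differently. Closed maximal flats generate torsion in degree $n-1$ whose $p$-rank grows at least like the $(n+1)$-st root of the volume, and unramified Hecke operators do not act on it through their degree. As a consequence, completed homology with $\Q_p$-coefficients is infinite dimensional in a degree below the tempered range. The flats are detected by an equivariant coherent Eisenstein class on an abelian variety in characteristic $p$ with endomorphism algebra $D$. We compute a sum of its periods in terms of a regulator of units modulo $p$.
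\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Homology of norm one groups of division algebras}
Let $K$ be an imaginary quadratic field, $D$ a central division algebra of degree $n\ge 3$ over $K$ and $G=\SL_1(D)$. A torsion free congruence subgroup $\Gamma\subset G(K)$ is the fundamental group of the closed manifold $\Gamma\backslash X$, where $X=\SL_n(\C)/\SU(n)$ has rank $n-1$. Tempered automorphic forms contribute to its cohomology only from degree $n(n-1)/2$ on.

In low degrees the rational cohomology is completely known. By the Jacquet--Langlands correspondence, $H^i(\Gamma,\C)$ consists of invariant forms for all $i\le n-1$ (Proposition \ref{prop:rational}). In these degrees the Betti numbers are therefore independent of the level, and every Hecke operator acts through its degree. It is natural to ask how much of this holds with integral coefficients. The problem is a case of two general questions.

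First, Calegari and Venkatesh \cite[\S10.3, (3)]{CV} ask whether Hecke operators act through their degree on the integral homology of an arithmetic group in degrees up to the rank. At the rank itself, many groups have rational classes which prevent this. For $\SL_1(D)$ there are none, so the question is one about torsion.

Second, Avramidi and Nguyen-Phan \cite{ANP} showed that closed maximal flats give non-zero homology classes for congruence subgroups of $\SL_n(\Z)$, and asked how fast their span grows. Studenmund and Tshishiku \cite{StT} obtained polynomial lower bounds for several split groups, and Wang \cite{Wang} constructed geometric cycles for certain cocompact lattices in $\SL_n(\mathbb R)$. These arguments use intersection numbers with totally geodesic cycles, and they produce rational classes. For $\SL_1(D)$ every closed maximal flat is rationally null-homologous.

Little is known about the size of the torsion in this situation. The deficiency of $\SL_n(\C)$ is $n-1\ge2$, so subexponential growth is expected \cite{BV}. For groups of deficiency greater than one, Ash, Gunnells, McConnell and Yasaki \cite[\S9]{AGMY} ask whether the growth might even be polynomial in the volume.

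\subsection*{The main results}
Throughout the paper we make the following assumption.
\begin{equation}\tag{H}\label{eq:H}
\text{$D$ is split at all primes not dividing the prime number $p$, and $p\ne2$ or $8\nmid n$.}
\end{equation}
Such algebras exist for every $K$, every $n$ and every odd $p$ which splits in $K$. For almost all primes $\fq$ of $K$, strong approximation gives a surjection $\Gamma\to\SL_n(\F_q)$, where $\F_q=\cO_K/\fq$. We write $\Gamma(\fq)$ for its kernel.

\begin{theorem*}[Torsion generated by flats, see Theorem \ref{thm:torsion}]
Every congruence subgroup of $G(K)$ contains a torsion free congruence subgroup $\Gamma$ with the following property. There are a set $\cQ$ of primes of $K$ of positive density and subgroups $\Gamma_r\subset\Gamma$ for $r\ge1$, defined by congruence conditions at $p$, such that for all $\fq\in\cQ$ and all $r$ the group $H_{n-1}(\Gamma_r(\fq),\Z)$ contains
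\[
(\Z/p^r\Z)^{q^{n-1}-1}.
\]
This subgroup lies in the finite group generated by the deck translates of the class $z_\fq$ of one closed maximal flat.
\end{theorem*}

The index of $\Gamma_r(\fq)$ in $\Gamma_r$ is less than $q^{n^2-1}$. Hence, for fixed $r$ and $\fq\in\cQ$,
\[
\dim H_{n-1}(\Gamma_r(\fq),\F_p)\gg \operatorname{vol}^{1/(n+1)}
\quad\text{and}\quad
\log\# H_{n-1}(\Gamma_r(\fq),\Z)_{\rm tors}\gg \operatorname{vol}^{1/(n+1)},
\]
while the rational Betti number is constant. In particular, the order of the torsion is not polynomially bounded. We know of no earlier lower bound of this kind for these groups outside the tempered range.

The same classes give a negative answer to the question of Calegari and Venkatesh for $\SL_1(D)$ in degree $n-1$.

\begin{theorem*}[Hecke action, see Theorem \ref{thm:hecke}]
For every $r\ge1$ and $\fq\in\cQ$ there is a set of primes $\fl$ of positive density, prime to the level, such that $T_\fl z_\fq\ne\deg(T_\fl)z_\fq$ in $H_{n-1}(\Gamma_r(\fq),\F_p)$.
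\end{theorem*}

Since $r$ is arbitrary and the tame level stays fixed, the first theorem also has a consequence in characteristic zero.

\begin{corollary*}[Completed homology, see Corollary \ref{cor:completed}]
For $\fq\in\cQ$ the $p$-adically completed homology $\widetilde H_i\otimes\Q_p$ of $\Gamma(\fq)$ is infinite dimensional for some $i$ with $1\le i\le n-1$.
\end{corollary*}

In these degrees no classical automorphic forms other than the constants contribute to cohomology, whatever the weight. We do not determine the exact rate of growth of the torsion, and we have no result for algebras which do not satisfy \eqref{eq:H}.

\subsection*{Overview of the approach to the theorems}
For the split group $\SL_n/K$, the non-invariant classes in degree $n-1$ come from Eisenstein series. The manifolds considered here have no cusps, and hence carry no Eisenstein series. However, Kings and Sprang \cite[\S2]{KS} attach an Eisenstein class of degree $d-1$ to any group of automorphisms of an abelian scheme of dimension $d$, by prescribing residues in equivariant coherent cohomology. We use their construction in a simplified form, in which the action of a finite group of translations replaces the completed Poincar\'e bundle. The topological version of the construction is due to Nori \cite{Nori}. For other applications of equivariant coherent cohomology see Du \cite{Du}, who treats $\GL_n$, and the work of Kallal and Venkatesh on indefinite theta functions described in \cite{Kallal}.

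In characteristic zero no abelian variety of dimension $n$ has an action of an order of $D$. In characteristic $p$, Tate's theorem provides one. Small congruence subgroups also act on its CM lift modulo $p^r$. We thus obtain Eisenstein classes modulo $p^r$. In degree zero there is a familiar counterpart, the restriction of Eisenstein series to supersingular elliptic curves \cite{Serre}.

The main difficulty is to prove that these classes are non-zero, since they have no constant term and no Fourier expansion. We restrict them to the infinitesimal group scheme of $p^m$-torsion points, translated by $\fq$-torsion points, and evaluate them on a torus of units. A distribution relation shows that the sum of these periods is governed by the action of the units on the formal group. The resulting local invariant is computed in Theorem \ref{thm:local}. Its leading coefficient is the $p$-adic regulator of the units, suitably normalized and reduced modulo $p$. This is an analogue, at a non-ordinary point in characteristic $p$, of Colmez's residue formula for $p$-adic zeta functions \cite{Colmez}. We take the units from a cyclic field, so that Brumer's theorem \cite{Brumer} makes the coefficient non-zero. The deck group then acts non-trivially on the flats. The lower bound follows from the minimal dimension of its non-trivial representations, an argument familiar from Sarnak and Xue \cite{SX}.

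\subsection*{Outline of the paper}
Section \ref{sec:setup} constructs the abelian scheme and chooses the levels. Section \ref{sec:class} defines the Eisenstein class and its periods. Section \ref{sec:computation} contains the computation on the formal group, from which the non-vanishing follows. The two theorems above are deduced in Section \ref{sec:application} and the corollary in Section \ref{sec:completed}. The appendix recalls the facts about rational cohomology that we use.

\section{Abelian schemes with an action of a division algebra}\label{sec:setup}
We realize $D$ as the endomorphism algebra of the reduction of a CM abelian variety, describe the action on the formal group, and choose the groups $\Gamma_r$.

\subsection{A CM type attached to $D$}
The local invariants of $D$ add up to zero. So \eqref{eq:H} implies that $p=\fp\ol\fp$ splits in $K$, and that $D$ has invariants $a/n$ at $\fp$ and $(n-a)/n$ at $\ol\fp$, where $0<a<n$ and $\gcd(a,n)=1$. As $n\ge3$, one has $a\ne n-a$.

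By the Grunwald--Wang theorem \cite[Ch.~X, Thm.~5]{AT} there is a totally real cyclic field $F$ of degree $n$ in which $p$ is inert and all primes dividing the discriminant $d_K$ split completely. The special case of that theorem is no obstruction, because we prescribe a non-trivial local character at $2$ only if $8\nmid n$. We put $L=KF$. This is a CM field, unramified at $p$, and $\fp$ and $\ol\fp$ are inert in $L/K$.

Let $\Lambda$ be a complete discrete valuation ring of characteristic zero with residue field $k=\ol\F_p$. Extend the $n$ embeddings $\cO_F\to\Lambda$ to embeddings
\[
\varphi_1,\dots,\varphi_n\colon\cO_L\to\Lambda
\]
such that $\varphi_j$ induces the prime $\fp$ of $K$ for $j\le a$ and the prime $\ol\fp$ for $j>a$. They form a CM type of $L$. Abelian varieties with CM have potentially good reduction \cite{ST}. After a finite extension of $\Lambda$ there is therefore an abelian scheme $\cA/\Lambda$ of dimension $n$ with an action of $\cO_L$, such that $\cO_L$ acts on $\Lie\cA$ by $\varphi_1\oplus\dots\oplus\varphi_n$. We write
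\[
\cA_r=\cA\otimes\Lambda/p^r,\qquad A=\cA\otimes k.
\]
The variety $A$ and all its endomorphisms descend to a finite field $\F_Q\supset\F_{p^n}$. Let $\pi\in\cO_L$ be the Frobenius endomorphism.

\begin{proposition}\label{prop:end}
After enlarging $\F_Q$, one has $\pi\in\fp\ol\fp\subset\cO_K$. There is an isomorphism of $K$-algebras $\End(A)\otimes\Q\cong D$, and $\End(\cA_r)$ is a subring of $\End(A)$ whose index is a power of $p$.
\end{proposition}

\begin{proof}
The ideal $\pi\cO_L$ is supported on $\fp\cO_L$ and $\ol\fp\cO_L$, which are stable under $\Gal(L/K)$. For $\sigma$ in this group, $\sigma(\pi)/\pi$ is thus a unit with all archimedean absolute values equal to one. It is a root of unity, so a power of $\pi$ lies in $K$. We replace $\pi$ by this power.

The Shimura--Taniyama formula \cite[Lemme 5]{Tate} gives
\[
\frac{\ord_\fp\pi}{\ord_\fp Q}=\frac an,\qquad
\frac{\ord_{\ol\fp}\pi}{\ord_{\ol\fp}Q}=\frac{n-a}n .
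\]
These numbers are positive and distinct, so $\pi\in\fp\ol\fp$ and $\Q(\pi)=K$. By Tate's theorem \cite[Th\'eor\`eme 1]{Tate}, $\End(A)\otimes\Q$ is central simple of degree $n$ over $K$. Its invariants are these two numbers at $\fp$ and $\ol\fp$, and zero elsewhere. Hence it is isomorphic to $D$. The last assertion is Drinfeld's rigidity lemma \cite[Lemma 1.1.3]{Katz}.
\end{proof}

From now on we identify $D$ with $\End(A)\otimes\Q$. Then $L$ is a maximal subfield of $D$.

\subsection{The formal group}
The ring $\cO_K\otimes\Z_p=\Z_p\times\Z_p$ acts on the formal group of $A$ and splits it, over $\F_Q$, into $\cO_L$-stable factors $\widehat A_\fp\times\widehat A_{\ol\fp}$. Choose coordinates $x_1,\dots,x_a$ on the first factor and $x_{a+1},\dots,x_n$ on the second, defined over $\F_Q$, such that $\cO_L$ acts on the cotangent vector $dx_j$ by $\varphi_j$. The completed local ring of $A$ at $0$ is
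\[
R=k[[x_1,\dots,x_n]].
\]
We also write $\varphi_j$ for the induced map $\cO_L\to k$.

\begin{lemma}\label{lem:formal}
Let $m\ge1$ be divisible by $\ord_\fp\pi$ and by $\ord_{\ol\fp}\pi$. There are integers $e_j\ge2$ and constants $u_j\in k^\times$ with the following properties.
\begin{enumerate}
\item One has $A[p^m]=\Spec R/J$, where $J=(x_1^{e_1},\dots,x_n^{e_n})$.
\item Give $x_j$ the weight $\wt(x_j)=1/(e_j-1)$. Then for all $b\in\cO_L$
\[
(1+p^mb)^*x_j=x_j+u_j\varphi_j(b)\,x_j^{e_j}+(\text{terms of weight}>\wt(x_j)+1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
As $p^m$ divides a power of $\pi$, the group scheme $A[p^m]$ is infinitesimal. On $\widehat A_\fp$ the ring $\cO_K$ acts through its completion at $\fp$. There $p^m=u\pi^i$ with $u\in\Z_p^\times$ and $i\ge1$. For $j\le a$ put $e_j=Q^i$ and $u_j=u\bmod p$. Since $(\pi^i)^*x_j=x_j^{e_j}$, these powers generate the ideal of $\widehat A_\fp[p^m]$. Moreover, $(p^mb)^*x_j$ equals $u_j\varphi_j(b)x_j^{e_j}$ up to terms of higher degree in $x_1,\dots,x_a$. When we add the identity by means of the formal group law, the mixed terms have degree greater than $e_j$. The second factor is treated in the same way. Finally, $x_j^{e_j}$ has weight $\wt(x_j)+1$.
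\end{proof}

\subsection{Units and set up}\label{subsec:setup}
We identify the torsion points of order prime to $p$ on $\cA$, $\cA_r$ and $A$. Fix a prime number $c\nmid pd_F$ and a point $t$ of order $c$, and let $C$ be the group generated by $t$. Let $\Gamma\subset G(K)$ be any torsion free congruence subgroup which lies in $\End(A)^\times$ and fixes $t$. Every congruence subgroup contains such a group.

Since $p$ does not divide both $a$ and $n-a$, we can fix $\beta\in\cO_K$ with
\begin{equation}\label{eq:beta}
\sum_{j=1}^n\varphi_j(\beta)=a\varphi_1(\beta)+(n-a)\varphi_n(\beta)\ne0\quad\text{in }k.
\end{equation}

\begin{lemma}[Regulator modulo $p$]\label{lem:units}
The group $E_m=\{\varepsilon\in\Gamma\cap\cO_F^\times\mid\varepsilon\equiv1\bmod p^m\}$ is free of rank $n-1$. Let $\varepsilon_i=1+p^m\beta_i$, for $1\le i\le n-1$, be a basis of it, and put $\beta_n=\beta$. If $m$ is sufficiently large, then
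\[
\det\bigl(\varphi_j(\beta_i)\bigr)_{1\le i,j\le n}\ne0\quad\text{in }k.
\]
\end{lemma}

\begin{proof}
The reduced norm restricts to $N_{F/\Q}$ on $F$. So $E_m$ has finite index in $\cO_F^\times$, which gives the first assertion.

Let $M\subset\cO_F\otimes\Z_p$ be the lattice of elements of trace zero. Leopoldt's conjecture holds for the abelian field $F$ by \cite{Brumer}. Thus the $p$-adic logarithm maps $E_2\otimes\Z_p$ isomorphically onto a sublattice $M'\subset M$ of finite index. Take $m\ge2$ with $p^mM\subset M'$. Then $E_m$ is the kernel of $E_2\to M'/p^mM$, so the $\log\varepsilon_i$ form a basis of $p^mM$. As $\log\varepsilon_i\equiv p^m\beta_i\bmod p^{m+1}$, the $\beta_i$ with $i<n$ reduce to a basis of $M/pM$.

Since $p$ is unramified in $F$, the $\varphi_j$ identify $M\otimes k$ with the hyperplane in $k^n$ on which the coordinates add up to zero. The first $n-1$ rows of the matrix span this hyperplane. By \eqref{eq:beta} the last row does not lie in it.
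\end{proof}

\begin{definition}\label{def:Q}
Let $\cQ$ be the set of primes $\fq$ of $K$ which are inert in $L$ and have a generator $\alpha$ with
\[
\alpha\equiv1+p^2\beta\bmod p^3,\qquad\alpha\equiv1\bmod c.
\]
We omit the finitely many primes at which $\End(A)$ is not a full matrix ring or the level of $\Gamma$ is not the full special linear group of this ring.
\end{definition}

Every non-trivial subextension of $L/K$ is ramified above a prime dividing $d_F$, because $d_F$ is prime to $d_K$. So $L$ is linearly disjoint over $K$ from the ray class field of modulus $p^3c$. By Chebotarev's theorem, $\cQ$ has positive density.

\begin{notation}\label{not:setup}
Given $r\ge1$, choose $m\ge r$ such that Lemmas \ref{lem:formal} and \ref{lem:units} apply and $\nu:=p^{m-2}>n$. Put
\[
\Gamma_r=\Gamma\cap\bigl(1+p^m\End(\cA_r)\bigr),\qquad E=E_m=\Gamma_r\cap\cO_F^\times,\qquad Z=\cA_r[p^m].
\]
For $\fq=(\alpha)\in\cQ$ we put
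\[
V=\ker(\alpha\colon A\to A),\qquad V'=V\sm\{0\},\qquad E(\fq)=E\cap\Gamma_r(\fq).
\]
We fix a generator $[E]$ of $H_{n-1}(E,\Z)\cong\Z$. Its transfer is a generator of $H_{n-1}(E(\fq),\Z)$, whose image we denote by
\[
z_\fq\in H_{n-1}(\Gamma_r(\fq),\Z).
\]
\end{notation}

An element $\gamma$ of an $\cO_K$-order of $D$ with reduced norm one has its inverse in $\cO_K[\gamma]$, so $\Gamma_r$ is a group. By Proposition \ref{prop:end} it is cut out of $\Gamma$ by a congruence condition at $p$. It acts on $\cA_r$, and it acts trivially on $C$, on $Z$ and on $\Lie\cA_r$.

The isogeny $\alpha$ is \'etale of degree $q^n$ and is the identity on $C$, so $V\cap C=0$. The group $V$ is a line over the field $\cO_L/\fq\cO_L=\F_{q^n}$. Hence every point of $V'$ has stabilizer $E(\fq)$ in $E$. As a module over $\Gamma_r/\Gamma_r(\fq)=\SL_n(\F_q)$, the group $V$ is the standard representation.

The elements of $L$ of relative norm one define a maximal torus of $G$. It acts by translations on a maximal flat of $X$, and $E(\fq)$ acts as a lattice. The class of the resulting closed flat in $\Gamma_r(\fq)\backslash X$ is $z_\fq$.

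\section{Equivariant coherent Eisenstein classes}\label{sec:class}
We now construct a class in the equivariant cohomology of $\cA_r\sm C$. The method, a vanishing theorem combined with the localization sequence, is that of \cite[\S2.3]{KS}.

\subsection{Classes with prescribed residues}
Let $\Delta$ be a group acting on a scheme $Y$. We write $H^i(Y,\Delta)$ for the equivariant cohomology of the structure sheaf, that is, the hypercohomology of $\Delta$ with coefficients in $R\Gamma(Y,\cO_Y)$. We refer to \cite[Ch.~V]{Groth} and \cite[Appendix A]{KS}. There is a spectral sequence
\[
H^i(\Delta,H^j(Y,\cO_Y))\Rightarrow H^{i+j}(Y,\Delta).
\]
There are also a version with supports and a localization sequence. Restriction to subgroups and corestriction from subgroups of finite index commute with equivariant pull-backs and with the boundary map $\partial$ of the localization sequence.

Let $B$ be $\cA_r$ or $A$, and let $\Delta\subset\Gamma_r$ be a subgroup. Let $T$ be a finite set of torsion points of order prime to $p$, stable under $\Delta$ and under the translations $\tau_y$ with $y\in C$. As $B$ is smooth of dimension $n$ over an Artin ring, $H^j_T(B,\cO_B)$ vanishes for $j\ne n$. Hence $H^n_T(B,\Delta)=H^n_T(B,\cO_B)^\Delta$.

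Lift the $x_j$ to formal coordinates on $\cA_r$. We denote by $\delta_0\in H^n_{\{0\}}(B,\cO_B)$ the class of $1/(x_1\cdots x_n)$, and by $\delta_y$ its translate to a torsion point $y$. A change of coordinates multiplies $\delta_0$ by the inverse of the Jacobian determinant at $0$. So an endomorphism $f$ of $B$ which is the identity on $\Lie B$ satisfies
\begin{equation}\label{eq:delta}
f^*\delta_y=\sum_{f(y')=y}\delta_{y'}.
\end{equation}

For a $\Z_p[C]$-module $M$, let $M^\flat$ be the kernel of the sum over $C$. Since $c\ne p$, the functor $M\mapsto M^\flat$ is exact. The translations by $C$ commute with $\Delta$, so they act on all the cohomology groups above.

\begin{proposition}\label{prop:residue}
The boundary map is an isomorphism
\[
\partial\colon H^{n-1}(B\sm T,\Delta)^\flat\xrightarrow{\ \sim\ }\bigl(H^n_T(B,\cO_B)^\Delta\bigr)^\flat .
\]
\end{proposition}

\begin{proof}
Translations act trivially on $H^*(A,\cO_A)=\bigwedge^*H^1(A,\cO_A)$, so $H^*(A,\cO_A)^\flat=0$. The sheaf $\cO_B$ has a finite $C$-stable filtration with graded pieces $\cO_A$, which gives $H^*(B,\cO_B)^\flat=0$. By the spectral sequence, $H^*(B,\Delta)^\flat=0$. The localization sequence now gives the assertion.
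\end{proof}

\begin{definition}
The \emph{Eisenstein class} is the unique class
\[
\xi\in H^{n-1}(\cA_r\sm C,\Gamma_r)^\flat\quad\text{with}\quad\partial\xi=\delta_0-\delta_t .
\]
\end{definition}

Its restrictions to $A$ and to subgroups of $\Gamma_r$ have the same boundary. We denote them by $\xi$ as well.

\subsection{The period map}
For $x\in V'$ the morphism
\[
i_x\colon Z\to\cA_r\sm C,\qquad y\mapsto y+x,
\]
is equivariant for $\Gamma_r(\fq)$. This group acts trivially on the affine scheme $Z$. So $i_x^*\xi$ lies in the group cohomology $H^{n-1}(\Gamma_r(\fq),\cO(Z))$ with trivial coefficients.

\begin{definition}
The \emph{period map} is the homomorphism
\[
P\colon H_{n-1}(\Gamma_r(\fq),\Z)\to\Map(V',\cO(Z)),\qquad P(z)(x)=\langle i_x^*\xi,z\rangle .
\]
Its target is a free $\Lambda/p^r$-module of finite rank. We write $\ol P$ for its reduction modulo the maximal ideal of $\Lambda$, which takes values in $\Map(V',R/J)$.
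\end{definition}

For $\gamma\in\Gamma_r$ one has $\gamma\circ i_x=i_{\gamma x}$. Since $\xi$ is a class for the whole group $\Gamma_r$, it follows that
\begin{equation}\label{eq:equivariance}
P(\gamma z)(\gamma x)=P(z)(x).
\end{equation}
Thus $P$ is equivariant for the deck group $\SL_n(\F_q)$.

\subsection{The distribution relation}
We now work over $k$ and with the group $E$. For $x\in V'$ the translation $\tau_x$ maps $A\sm(C+V')$ into $A\sm C$, and it commutes with $E(\fq)$ and with $C$. We put
\[
\eta=\sum_{x\in E\backslash V'}\cor_{E(\fq)}^E(\tau_x^*\xi)\in H^{n-1}(A\sm(C+V'),E)^\flat .
\]
The origin does not lie in $C+V'$, so $\eta$ can be pulled back to $\Spec R$ and to $\Spec R/J$. Corestriction is adjoint to the transfer in homology, so
\begin{equation}\label{eq:etabar}
\ol\eta:=\bigl\langle\eta|_{\Spec R/J},[E]\bigr\rangle=\sum_{x\in E\backslash V'}\ol P(z_\fq)(x)\in R/J .
\end{equation}

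\begin{proposition}\label{prop:distribution}
In $H^{n-1}(A\sm(C+V),E)$ one has $\alpha^*\xi-\xi=\eta$.
\end{proposition}

\begin{proof}
The isogeny $\alpha$ commutes with $E$ and with the translations by $C$, so both sides lie in the $\flat$-part. It is the identity on $\Lie A$. By \eqref{eq:delta} the left hand side has boundary $\sum_{x\in V'}(\delta_x-\delta_{t+x})$. The boundary of $\cor(\tau_x^*\xi)$ is the sum of $\delta_{-y}-\delta_{t-y}$ over the points $y$ in the $E$-orbit of $x$. Hence the two sides have the same boundary, and Proposition \ref{prop:residue} applies.
\end{proof}

\section{Explicit computation of the periods on a flat}\label{sec:computation}
The aim of this section is to show that the sum \eqref{eq:etabar} is non-zero. We deduce this from a statement about automorphisms of a power series ring.

\subsection{A local residue formula}
Let $\fm$ be the maximal ideal of $R$ and $U=\Spec R\sm\{\fm\}$. In the next theorem $e_1,\dots,e_n\ge2$ can be any integers. As before, $J=(x_1^{e_1},\dots,x_n^{e_n})$ and $\wt(x_j)=1/(e_j-1)$.

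\begin{theorem}[Local residue formula]\label{thm:local}
Let $\gamma_1,\dots,\gamma_n$ be commuting $k$-automorphisms of $R$ which are the identity modulo $J$ and satisfy
\[
\gamma_ix_j=x_j+a_{ij}x_j^{e_j}+(\text{terms of weight}>\wt(x_j)+1),
\]
where $a_{ij}\in k$. Let $\Delta=\Z^{n-1}$ act through $\gamma_1,\dots,\gamma_{n-1}$. Suppose that $\xi_0\in H^{n-1}(U,\Delta)$ and $\eta_0\in H^{n-1}(\Delta,R)$ satisfy
\[
\partial\xi_0=\delta_0,\qquad\gamma_n\xi_0-\xi_0=\eta_0|_U .
\]
Then, up to a factor in $k^\times$, the image of $\eta_0$ in $H^{n-1}(\Delta,R/J)\cong R/J$ is
\[
\det(a_{ij})\prod_{j=1}^nx_j^{e_j-2}+(\text{terms of higher weight}).
\]
In particular, it is non-zero if $\det(a_{ij})\ne0$.
\end{theorem}

We postpone the proof to Section \ref{subsec:proof}.

\subsection{Non-vanishing of the periods}

\begin{theorem}\label{thm:nonvanishing}
For every $\fq=(\alpha)\in\cQ$ the element $\ol\eta\in R/J$ satisfies
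\[
(\alpha^*-1)^{\nu-1}\,\ol\eta\ne0,\qquad(\alpha^*-1)^{\nu}\,\ol\eta=0 .
\]
\end{theorem}

\begin{proof}
Recall that $\nu=p^{m-2}$. By Definition \ref{def:Q} one has $\alpha^\nu\equiv1+p^m\beta\bmod p^{m+1}$. In particular $(\alpha^*-1)^\nu=(\alpha^\nu)^*-1$ vanishes on $R/J$.

Put $\gamma_i=\varepsilon_i^*$ for $i<n$ and $\gamma_n=(\alpha^\nu)^*$. By Lemma \ref{lem:formal} these automorphisms satisfy the hypotheses of Theorem \ref{thm:local} with $a_{ij}=u_j\varphi_j(\beta_i)$. By Lemma \ref{lem:units}, $\det(a_{ij})\ne0$. Let $\xi_0$ be the pull-back of $\xi$ to $U$. It has boundary $\delta_0$, and Proposition \ref{prop:distribution} gives
\[
\gamma_n\xi_0-\xi_0=(\alpha^*-1)^\nu\xi_0=\bigl((\alpha^*-1)^{\nu-1}\eta|_{\Spec R}\bigr)\big|_U .
\]
Now apply Theorem \ref{thm:local} with $\eta_0=(\alpha^*-1)^{\nu-1}\eta|_{\Spec R}$.
\end{proof}

\begin{corollary}\label{cor:nonconstant}
The function $\ol P(z_\fq)\colon V'\to R/J$ is not constant.
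\end{corollary}

\begin{proof}
The set $V'$ is a torsor under $\F_{q^n}^\times$, and $E$ acts through the kernel of the norm to $\F_q^\times$. So the number of orbits is divisible by $q-1$. As $q=N_{K/\Q}(\alpha)\equiv1\bmod p$, it is divisible by $p$. If the function were constant, the sum \eqref{eq:etabar} would vanish, contrary to Theorem \ref{thm:nonvanishing}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}\label{subsec:proof}
The $\gamma_i$ need not preserve the divisors $x_j=0$, so they need not act on the \v Cech complex of $U$. They do act on its completion for the weight.

For $S\subset\{1,\dots,n\}$ let $R_S$ be the ring of formal sums $\sum_wf_w$, where $f_w$ is homogeneous of weight $w$ in $k[x_1,\dots,x_n][x_j^{-1}\mid j\in S]$ and the occurring weights are bounded below. All weights lie in a discrete subgroup of $\Q$, and $R_\emptyset=R$.

For $j\in S$ one has $\gamma_ix_j=x_j(1+h)$, where $h\in R_S$ is the sum of $a_{ij}x_j^{e_j-1}$ and of terms of weight greater than $1$. So substitution extends the $\gamma_i$ to commuting automorphisms of $R_S$. The operator $\gamma_i-1$ raises weights by at least $1$. Its part which raises them by exactly $1$ is the derivation
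\begin{equation}\label{eq:derivation}
v_i=\sum_{j=1}^na_{ij}\,x_j^{e_j}\frac{\partial}{\partial x_j}.
\end{equation}

Let $\omega_1,\dots,\omega_n$ be exterior variables and put $\omega_S=\prod_{j\in S}\omega_j$. We consider the complex
\[
\cC=\bigoplus_SR_S\,\omega_S,
\]
graded by $\#S$, whose differential is left multiplication by $\omega_1+\dots+\omega_n$. Let $\cC^{\ge1}$ be the subcomplex in positive degrees, and put $w_0=-\sum_j\wt(x_j)$.

\begin{lemma}\label{lem:cech}
\begin{enumerate}
\item The cohomology of $\cC$ is concentrated in degree $n$. The monomials in which all exponents are negative form a basis of $H^n(\cC)$. They have weight at most $w_0$.
\item The group $H^i(U,\Delta)$ is the hypercohomology $H^{i+1}(\Delta,\cC^{\ge1})$, compatibly with $\gamma_n$. The restriction $H^i(\Delta,R)\to H^i(U,\Delta)$ is induced by the differential $R\to\cC^1$.
\item Under the resulting isomorphism $H^n_\fm(R)=H^{n-1}(U,\cO_U)\cong H^n(\cC)$, the class $\delta_0$ corresponds to a non-zero multiple of $1/(x_1\cdots x_n)$.
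\end{enumerate}
\end{lemma}

\begin{proof}
In each weight, $\cC$ agrees with the extended \v Cech complex of the polynomial ring for $x_1,\dots,x_n$. This gives (1).

By (1), every cohomology class of $\cC$ is killed by a power of $\fm$. The associated complex of quasi-coherent sheaves is therefore exact on $U$. So $\cC^{\ge1}$ defines a resolution of $\cO_U$, equivariant for all the $\gamma_i$. If $j\in S$, then $x_j$ is invertible in $R_S$, and all local cohomology groups $H^*_\fm(R_S)$ vanish. Hence the sheaf on $U$ attached to $R_S$ is acyclic, with global sections $R_S$. This proves (2).

The isomorphism in (3) is $R$-linear, and both elements span the subspace killed by $\fm$.
\end{proof}

Let $\theta_1,\dots,\theta_n$ be further exterior variables, which anticommute with the $\omega_j$. For $s=n-1$ or $s=n$, the hypercohomology of $\Z^s$ with coefficients in $\cC$ is computed by the Koszul complex
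\[
\cK_s=\cC\otimes\bigwedge(\theta_1,\dots,\theta_s),\qquad
d_s=\sum_{j=1}^n\omega_j+\sum_{i=1}^s\theta_i(\gamma_i-1).
\]
Let $Y\in\cK_n$ be a cocycle of degree $n$. We write $\operatorname{pol}(Y)\in H^n(\cC)$ for the class of its coefficient of $\omega_1\cdots\omega_n$, and $\operatorname{reg}(Y)\in R/J$ for the class of its coefficient of $\theta_1\cdots\theta_n$.

\begin{lemma}\label{lem:cocycle}
If $\operatorname{pol}(Y)=1/(x_1\cdots x_n)$, then
\[
\operatorname{reg}(Y)=(-1)^n\det(a_{ij})\prod_{j=1}^nx_j^{e_j-2}+(\text{terms of higher weight}).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:cech}(1), the map $\operatorname{pol}$ identifies $H^n(\cK_n)$ with the invariants of $\Z^n$ in $H^n(\cC)$. The map $\operatorname{reg}$ vanishes on coboundaries, because $(\gamma_i-1)R\subset J$. So $\operatorname{reg}(Y)$ depends only on $\operatorname{pol}(Y)$, and it is enough to construct one cocycle with the stated values.

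Give the $\omega_j$ weight $0$ and the $\theta_i$ weight $-1$. Then $d_n$ does not lower weights. By \eqref{eq:derivation} its weight preserving part is
\[
d^0=\sum_j\omega_j+\sum_i\theta_iv_i=\sum_jd^0_j,
\quad\text{where}\quad
d^0_j=\omega_j+\theta'_j\,x_j^{e_j}\frac{\partial}{\partial x_j},\quad
\theta'_j=\sum_ia_{ij}\theta_i .
\]
The cohomology of $\cK_n$ for $\sum_j\omega_j$ alone is $H^n(\cC)\otimes\bigwedge(\theta_1,\dots,\theta_n)$, which has weights at most $w_0$. Filtering by the degree in the $\theta_i$, we see that
\begin{equation}\label{eq:acyclic}
(\cK_n,d^0)\text{ is exact in every weight }w>w_0 .
\end{equation}

Put $y_j=x_j^{-1}\omega_j-x_j^{e_j-2}\theta'_j$. This element is homogeneous of weight $-\wt(x_j)$, and
\[
d^0_jy_j=-x_j^{e_j-2}(\omega_j\theta'_j+\theta'_j\omega_j)=0 .
\]
For $l\ne j$ the operator $d^0_j$ anticommutes with multiplication by $y_l$. Hence $Y_0=y_1\cdots y_n$ satisfies $d^0Y_0=0$. It has weight $w_0$, and it lies in $\cK_n$ because $x_j^{-1}$ occurs only together with $\omega_j$.

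It follows that $d_nY_0$ has only components of weight greater than $w_0$. Its component of lowest weight is killed by $d^0$. By \eqref{eq:acyclic} we can remove this component by adding to $Y_0$ an element of the same weight. Repeating this step, we obtain in the limit a cocycle
\[
Y=Y_0+(\text{terms of weight}>w_0).
\]
By Lemma \ref{lem:cech}(1) the correction terms do not contribute to $\operatorname{pol}(Y)$, so $\operatorname{pol}(Y)=1/(x_1\cdots x_n)$. Since $\theta'_1\cdots\theta'_n=\det(a_{ij})\,\theta_1\cdots\theta_n$, the value of $\operatorname{reg}(Y)$ is as stated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By Lemma \ref{lem:cech}(2), the class $\xi_0$ is represented by a cocycle $y\in\cK_{n-1}$ of degree $n$. By Lemma \ref{lem:cech}(3), its coefficient of $\omega_1\cdots\omega_n$ represents a non-zero multiple of $1/(x_1\cdots x_n)$. The class $\eta_0$ is represented by $f\theta_1\cdots\theta_{n-1}$ with $f\in R$.

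The equation $\gamma_n\xi_0-\xi_0=\eta_0|_U$ means that $(\gamma_n-1)y=d_{n-1}y'$ for an element
\[
y'=\pm f\theta_1\cdots\theta_{n-1}+(\text{terms containing some }\omega_j)\in\cK_{n-1}.
\]
Put $Y=y+\theta_ny'$. Then
\[
d_nY=\theta_n(\gamma_n-1)y-\theta_nd_{n-1}y'=0 .
\]
Moreover, $\operatorname{pol}(Y)$ is a non-zero multiple of $1/(x_1\cdots x_n)$ and $\operatorname{reg}(Y)=\pm f$. Lemma \ref{lem:cocycle} gives the formula for $f$ modulo $J$. For the last assertion, note that $J$ is a monomial ideal which does not contain $\prod_jx_j^{e_j-2}$.
\end{proof}

\section{Application to torsion and Hecke operators}\label{sec:application}
We deduce the two theorems of the introduction. We keep Notation \ref{not:setup}.

\subsection{Torsion generated by flats}
Let $N\cong\F_q^{n-1}$ be the unipotent radical of the stabilizer of a line in $\SL_n(\F_q)$.

\begin{lemma}\label{lem:dimension}
Let $M$ be a $k[\SL_n(\F_q)]$-module with non-trivial action. Then $N$ acts non-trivially on $M$, and $\dim_kM\ge q^{n-1}-1$.
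\end{lemma}

\begin{proof}
The conjugates of $N$ generate $\SL_n(\F_q)$, which gives the first assertion. As $p\nmid q$, the module $M$ is a direct sum of characters of $N$. Since $n\ge3$, the subgroup $\SL_{n-1}(\F_q)$ of the normalizer of $N$ permutes the $q^{n-1}-1$ non-trivial characters transitively. So all of them occur.
\end{proof}

\begin{theorem}[Torsion generated by flats]\label{thm:torsion}
Let $r\ge1$ and $\fq\in\cQ$. The translates of $z_\fq$ under $\SL_n(\F_q)$ generate a finite subgroup of $H_{n-1}(\Gamma_r(\fq),\Z)$, and this subgroup contains $(\Z/p^r\Z)^{q^{n-1}-1}$.
\end{theorem}

\begin{proof}
The subgroup is finite by Corollary \ref{cor:flats}. The group $\SL_n(\F_q)$ is transitive on $V'$, so by Corollary \ref{cor:nonconstant} it does not fix $\ol P(z_\fq)$. Put $h=q^{n-1}-1$. By \eqref{eq:equivariance} and Lemma \ref{lem:dimension} there are translates $z_1,\dots,z_h$ of $z_\fq$ such that the $\ol P(z_i)$ are linearly independent over $k$.

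By Nakayama's lemma, the $P(z_i)$ are part of a basis of the free $\Lambda/p^r$-module $\Map(V',\cO(Z))$. They therefore generate a group isomorphic to $(\Z/p^r\Z)^h$. A finite abelian group which has this group as a subquotient also contains it as a subgroup.
\end{proof}

\subsection{The action of Hecke operators}
Fix $r$ and $\fq=(\alpha)\in\cQ$, and write $\Gamma'=\Gamma_r(\fq)$. We first specify the Hecke operators that we use.

Choose a positive integer $M$ divisible by $p^mcq$, such that $\Gamma'$ contains $G(K)\cap(1+M\End(A))$ and $\End(A)$ is a full matrix ring at all primes not dividing $M$. Choose $\mu\in\cO_K$ congruent to $\alpha$ modulo the $p$-part of $M$ and to $1$ modulo the rest of $M$. Let $\fl$ be a prime of $K$ with a generator $\lambda$ such that, at each prime dividing $M$, the quotient $\lambda/\mu^n$ has a local $n$-th root congruent to $1$ modulo $M$. All primes in a suitable ray class have this property, so these $\fl$ have positive density.

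There is an element $g\in\End(A)$ of reduced norm $\lambda$ with $g\equiv\mu\bmod M\End(A)$. Indeed, $\mu(\lambda/\mu^n)^{1/n}$ is a local solution at the primes dividing $M$, and $\operatorname{diag}(\lambda,1,\dots,1)$ is one at the other primes. The reduced norm $D^\times\to K^\times$ is surjective, so strong approximation for $G$ gives a global solution.

The kernel of $g$ is a line in $A[\fl]\cong(\cO_K/\fl)^n$. Let $\Gamma''\subset\Gamma'$ be its stabilizer. For $\gamma\in\Gamma'$ the conjugate $g\gamma g^{-1}$ lies in $\End(A)$ if and only if $\gamma\in\Gamma''$, and it is then congruent to $\gamma$ modulo $M$. Thus $\Gamma''=\Gamma'\cap g^{-1}\Gamma'g$. The Hecke operator $T_\fl$ on the homology of $\Gamma'$ is the transfer to $\Gamma''$, followed by the map induced by $\gamma\mapsto g\gamma g^{-1}$. Its degree is the number $d$ of lines in $A[\fl]$, because $\Gamma'$ permutes these lines transitively.

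\begin{proposition}\label{prop:hecke}
For all $z\in H_{n-1}(\Gamma',\Z)$ and $x\in V'$ one has
\[
\alpha^*\,\ol P(T_\fl z)(x)=\bigl((\alpha^*)^n+d-1\bigr)\,\ol P(z)(x)\quad\text{in }R/J .
\]
\end{proposition}

\begin{proof}
The isogenies $g$ and $\lambda$ of $A$ are the identity on $C$, on $V$ and on $\Lie A$. On $A[p^m]$ they act as $\alpha$ and $\alpha^n$. The morphism $g$ is equivariant with respect to the homomorphism $\Gamma''\to\Gamma'$, $\gamma\mapsto g\gamma g^{-1}$. By \eqref{eq:delta} the class
\[
g^*\xi\in H^{n-1}(A\sm(C+A[\fl]),\Gamma'')^\flat
\]
has boundary $\sum_{y\in\ker g}(\delta_y-\delta_{t+y})$. Every non-zero point of $A[\fl]$ lies on exactly one line, and $0$ lies on all $d$ lines. Comparing boundaries and using Proposition \ref{prop:residue}, we get
\[
\cor_{\Gamma''}^{\Gamma'}(g^*\xi)=\lambda^*\xi+(d-1)\xi .
\]
Over $k$ one has $g\circ i_x=i_x\circ\alpha$ and $\lambda\circ i_x=i_x\circ\alpha^n$. The assertion follows by pulling the identity back along $i_x$ and evaluating on $z$.
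\end{proof}

\begin{theorem}[Hecke action]\label{thm:hecke}
For every prime $\fl$ as above, $T_\fl z_\fq\ne d\,z_\fq$ in $H_{n-1}(\Gamma',\F_p)$.
\end{theorem}

\begin{proof}
Suppose that equality holds. Then $T_\fl z_\fq-dz_\fq$ is divisible by $p$ in $H_{n-1}(\Gamma',\Z)$, so it is killed by $\ol P$. Summing the formula of Proposition \ref{prop:hecke} over $x\in E\backslash V'$, we find that
\[
\bigl((\alpha^*)^n-d\,\alpha^*+d-1\bigr)\,\ol\eta=0 .
\]
By Theorem \ref{thm:nonvanishing} the minimal polynomial of $\alpha^*$ on $\ol\eta$ has degree $\nu$. Since $\nu>n$, this is a contradiction.
\end{proof}

\section{Completed homology}\label{sec:completed}
In this last section we fix $\fq\in\cQ$ and let $r$ grow.

Let $\cG$ be the closure of $\Gamma$ in $G(K\otimes\Q_p)$. For an open subgroup $\cG'\subset\cG$ put $\Gamma_{\cG'}=\Gamma\cap\cG'$. The groups $\Gamma_r$ are of this form. The completed homology
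\[
\widetilde H_i=\varprojlim_{\cG'}H_i(\Gamma_{\cG'}(\fq),\Z_p)
\]
carries commuting actions of $\cG$ and $\SL_n(\F_q)$. We need two standard facts, for which see \cite{CE}. The module $\widetilde H_i$ is finitely generated over the noetherian ring $\Z_p[[\cG]]$. For a continuous representation of $\cG'$ on a finite free $\Z_p$-module $W_0$ there is a Hochschild--Serre spectral sequence
\begin{equation}\label{eq:HS}
H_j(\cG',\widetilde H_i\otimes W_0)\Rightarrow H_{i+j}(\Gamma_{\cG'}(\fq),W_0),
\end{equation}
compatible with the action of $\SL_n(\F_q)$.

\begin{corollary}\label{cor:completed}
The space $\widetilde H_i\otimes\Q_p$ is infinite dimensional for some $i$ with $1\le i\le n-1$.
\end{corollary}

\begin{proof}
Consider the idempotent $\mathbf e=1-q^{1-n}\sum_{u\in N}u\in\Z_p[N]$. By Corollary \ref{cor:nonconstant} and Lemma \ref{lem:dimension}, some translate $z$ of $z_\fq$ has $\mathbf e\ol P(z)\ne0$. Then $\mathbf eP(z)$ has order $p^r$. So $\mathbf eH_{n-1}(\Gamma_r(\fq),\Z_p)$ is not killed by $p^{r-1}$.

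Suppose that $\mathbf e\widetilde H_i\otimes\Q_p=0$ for all $i\le n-1$. By finite generation these $\mathbf e\widetilde H_i$ are killed by a common power $p^b$. By \eqref{eq:HS}, the group $\mathbf eH_{n-1}(\Gamma_r(\fq),\Z_p)$ is then killed by $p^{nb}$ for every $r$, which is impossible.

Hence there is a smallest $i\le n-1$ for which $M_i=\mathbf e\widetilde H_i\otimes\Q_p$ is non-zero, and clearly $i\ge1$. Suppose that $M_i$ is finite dimensional. The group $\operatorname{Res}_{K/\Q}G$ is semisimple and simply connected. So on some open subgroup $\cG'$ the representation $M_i$ agrees with an algebraic representation of this group over $\Q_p$. Let $W$ be the dual of this algebraic representation. Applying \eqref{eq:HS} to a stable lattice in $W$ and using the minimality of $i$, we get
\[
\mathbf eH_i(\Gamma_{\cG'}(\fq),W)\cong(M_i\otimes W)_{\cG'}\ne0 .
\]
On the other hand, after choosing an embedding $\Q_p\subset\C$, Proposition \ref{prop:rational} shows that the deck group acts trivially on $H_i(\Gamma_{\cG'}(\fq),W)$. So $\mathbf e$ kills this space, a contradiction.
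\end{proof}

\appendix
\section{Rational cohomology up to the rank}
The following proposition is a consequence of known results. The argument is of the kind used by Clozel \cite{Clozel} for unitary groups of division algebras. It does not need \eqref{eq:H}.

\begin{proposition}\label{prop:rational}
Let $\Gamma'\subset G(K)$ be a torsion free congruence subgroup, and let $W$ be a finite dimensional complex representation of the real Lie group $\SL_n(\C)$. For $i\le n-1$, only the constant functions contribute to $H^i(\Gamma',W)$ in Matsushima's formula. In particular, $H^i(\Gamma',\C)$ consists of invariant forms, and a lattice containing $\Gamma'$ as a normal subgroup acts trivially on $H^i(\Gamma',W)$.
\end{proposition}

\begin{proof}
Suppose that a non-trivial irreducible representation $\Pi\subset L^2(\Gamma'\backslash\SL_n(\C))$ contributes. By \cite{Enright,VZ}, it is unitarily induced from a unitary character of a proper parabolic subgroup, say of type $(n_1,\dots,n_s)$, and it has no cohomology below degree $\sum_{u<v}n_un_v$. So the type is $(n-1,1)$, up to order. We normalize exponents by the absolute value $z\ol z$. Then the largest real part of a Langlands exponent of $\Pi$ is $(n-2)/2$.

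By \cite[Thm.~4.13]{HS}, $\Pi$ is the restriction of the archimedean component of a unitary automorphic representation of $D^\times$. By \cite[Thm.~5.1]{Bad}, this component is also that of a discrete automorphic representation of $\GL_n$ over $K$. By \cite{MW}, the latter is the Langlands quotient of
\[
\sigma|\cdot|^{(b-1)/2}\times\sigma|\cdot|^{(b-3)/2}\times\dots\times\sigma|\cdot|^{-(b-1)/2},
\]
where $b$ divides $n$ and $\sigma$ is unitary cuspidal on $\GL_{n/b}$. The real parts of the exponents of $\sigma_\infty$ are symmetric about $0$ and lie in $(-\frac12,\frac12)$, see \cite[Cor.~2.5]{JS}. Comparing the largest exponents gives $b-1\le n-2<b$, so $b=n-1$. For $n\ge3$ this does not divide $n$.
\end{proof}

\begin{corollary}\label{cor:flats}
The class of a closed maximal flat in $H_{n-1}(\Gamma',\Z)$ has finite order.
\end{corollary}

\begin{proof}
The restriction of an invariant $(n-1)$-form to a maximal flat of $X$ is a multiple of the volume form. It is invariant under the Weyl group, which contains reflections, so it vanishes. By Proposition \ref{prop:rational} the class of the flat pairs to zero with all of $H^{n-1}(\Gamma',\C)$.
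\end{proof}

\begin{thebibliography}{AGMY}

\bibitem[AT]{AT} E.~Artin and J.~Tate, \emph{Class field theory}, Benjamin, New York, 1968.

\bibitem[AGMY]{AGMY} A.~Ash, P.~E.~Gunnells, M.~McConnell and D.~Yasaki, \emph{On the growth of torsion in the cohomology of arithmetic groups}, J. Inst. Math. Jussieu \textbf{19} (2020); arXiv:1608.05858.

\bibitem[ANP]{ANP} G.~Avramidi and T.~T.~Nguyen-Phan, \emph{Flat cycles in the homology of $\Gamma\backslash\SL_m\mathbb R/\mathrm{SO}(m)$}, Comment. Math. Helv. \textbf{90} (2015); arXiv:1205.5016.

\bibitem[Ba]{Bad} A.~I.~Badulescu, \emph{Global Jacquet--Langlands correspondence, multiplicity one and classification of automorphic representations}, with an appendix by N.~Grbac, Invent. Math. \textbf{172} (2008).

\bibitem[BV]{BV} N.~Bergeron and A.~Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu \textbf{12} (2013); arXiv:1004.1083.

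\bibitem[Br]{Brumer} A.~Brumer, \emph{On the units of algebraic number fields}, Mathematika \textbf{14} (1967).

\bibitem[CE]{CE} F.~Calegari and M.~Emerton, \emph{Completed cohomology---a survey}, in: Non-abelian fundamental groups and Iwasawa theory, London Math. Soc. Lecture Note Ser. \textbf{393}, 2012.

\bibitem[CV]{CV} F.~Calegari and A.~Venkatesh, \emph{A torsion Jacquet--Langlands correspondence}, Ast\'erisque \textbf{409} (2019). Numbering as in arXiv:1212.3847.

\bibitem[Cl]{Clozel} L.~Clozel, \emph{On the cohomology of Kottwitz's arithmetic varieties}, Duke Math. J. \textbf{72} (1993).

\bibitem[Co]{Colmez} P.~Colmez, \emph{R\'esidu en $s=1$ des fonctions z\^eta $p$-adiques}, Invent. Math. \textbf{91} (1988).

\bibitem[Du]{Du} Z.~Du, \emph{Algebraic Eisenstein classes for $\GL_n$ with applications to the Bianchi case}, arXiv:2610.08375.

\bibitem[En]{Enright} T.~J.~Enright, \emph{Relative Lie algebra cohomology and unitary representations of complex Lie groups}, Duke Math. J. \textbf{46} (1979).

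\bibitem[Gr]{Groth} A.~Grothendieck, \emph{Sur quelques points d'alg\`ebre homologique}, T\^ohoku Math. J. \textbf{9} (1957).

\bibitem[HS]{HS} K.~Hiraga and H.~Saito, \emph{On $L$-packets for inner forms of $\SL_n$}, Mem. Amer. Math. Soc. \textbf{215} (2012).

\bibitem[JS]{JS} H.~Jacquet and J.~A.~Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. \textbf{103} (1981).

\bibitem[Kal]{Kallal} K.~Kallal, \emph{A Fourier expansion principle for coherent cohomology of powers of Tate curves}, arXiv:2610.25772.

\bibitem[Kat]{Katz} N.~M.~Katz, \emph{Serre--Tate local moduli}, in: Surfaces alg\'ebriques, Lecture Notes in Math. \textbf{868}, Springer, 1981.

\bibitem[KS]{KS} G.~Kings and J.~Sprang, \emph{Eisenstein--Kronecker classes, integrality of critical values of Hecke $L$-functions and $p$-adic interpolation}, Ann. of Math. \textbf{202} (2025).

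\bibitem[MW]{MW} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989).

\bibitem[No]{Nori} M.~V.~Nori, \emph{Some Eisenstein cohomology classes for the integral unimodular group}, Proceedings of the International Congress of Mathematicians (Z\"urich, 1994), Birkh\"auser, 1995.

\bibitem[SX]{SX} P.~Sarnak and X.~Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. \textbf{64} (1991).

\bibitem[Se]{Serre} J.-P.~Serre, \emph{Two letters on quaternions and modular forms (mod $p$)}, Israel J. Math. \textbf{95} (1996).

\bibitem[SeT]{ST} J.-P.~Serre and J.~Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. \textbf{88} (1968).

\bibitem[StT]{StT} D.~Studenmund and B.~Tshishiku, \emph{Counting flat cycles in the homology of locally symmetric spaces}, arXiv:2206.11986.

\bibitem[Ta]{Tate} J.~Tate, \emph{Classes d'isog\'enie des vari\'et\'es ab\'eliennes sur un corps fini (d'apr\`es T.~Honda)}, S\'eminaire Bourbaki 1968/69, Exp.~352.

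\bibitem[VZ]{VZ} D.~A.~Vogan and G.~J.~Zuckerman, \emph{Unitary representations with nonzero cohomology}, Compositio Math. \textbf{53} (1984).

\bibitem[Wa]{Wang} S.~Wang, \emph{Geometric cycles and bounded cohomology for a cocompact lattice in $\SL_n(\mathbb R)$}, arXiv:2010.08594.

\end{thebibliography}
\end{document}
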